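# The Rokhlin theorem for $\mathcal O_\infty$-stable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove simplicity from Nakamura's Rokhlin theorem. An automorphism of a separable nuclear $\mathcal O_\infty$-stable C\*-algebra has the Rokhlin property if and only if each of its nonzero powers is properly outer on every quotient to which that power descends. Without nuclearity we give a necessary and sufficient condition in terms of central sequences. We prove the corresponding characterizations of isometric shift absorption for all countable groups. We also show that every amenable action of a countable group on a separable $\mathcal O_\infty$-stable C\*-algebra is equivariantly $\mathcal O_\infty$-stable.

## 1. Introduction

Throughout, $A$ is a nonzero separable C\*-algebra, not necessarily unital, and $G$ is a countable discrete group with identity $e$. We write $|x|^2=x^*x$. Put $A_\infty=\ell^\infty(A)/c_0(A)$, and let
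$$F=F(A)=(A_\infty\cap A')/\{x\in A_\infty: xA=Ax=0\}$$
be Kirchberg's central sequence algebra [Kir]. It is unital. Induced automorphisms are denoted by the same letter as the original ones.

An automorphism $\alpha$ has the **Rokhlin property** if for every $M\ge1$ there are projections $p_i$ ($i\in\mathbb Z/M$) and $q_j$ ($j\in\mathbb Z/(M+1)$) in $F$ with
$$\sum_i p_i+\sum_j q_j=1,\qquad \alpha(p_i)=p_{i+1},\qquad \alpha(q_j)=q_{j+1}.$$
For unital $A$ this is the definition in [N1].

An action $\alpha:G\curvearrowright A$ is **isometrically shift-absorbing** [GS] if there is an isometry $s\in F$ with $s^*\alpha_g(s)=0$ for all $g\ne e$. It is **equivariantly $\mathcal O_\infty$-stable** if it is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal O_\infty}$.

For residually finite $G$, the **Rokhlin dimension** [HWZ, SWZ] is at most $d$ if the following holds. For every finite-index normal subgroup $H$, there are $d+1$ families of pairwise orthogonal positive contractions in $F$, each indexed equivariantly by $G/H$, with total sum $1$.

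### Previously known results

- Nakamura [N1] proved the Rokhlin property for approximately inner automorphisms with all nonzero powers outer, on unital UCT Kirchberg algebras with $K_1=0$. In [N2] he removed approximate innerness, the UCT and the condition on $K_1$.
- An action of a countable group on a Kirchberg algebra is isometrically shift-absorbing if and only if it is pointwise outer (Izumi–Matui [IM], Gabe–Szabó [GS]). For amenable residually finite groups, such actions have Rokhlin dimension at most one (Szabó [Sz2]; see also [V]).
- Equivariant $\mathcal O_\infty$-stability is known on Kirchberg algebras for actions of amenable groups [Sz2] and for amenable outer actions [GS]. Equivariant $\mathcal Z$-stability of all amenable actions on simple unital nuclear $\mathcal Z$-stable algebras was recently obtained in [OA1, Ga]. The von Neumann algebraic analogue is due to Szabó–Wouters [SW].
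- For non-simple algebras, the classification theorem of Pagliero–Szabó [PS] takes isometric shift absorption as a hypothesis. Kirchberg–Sierakowski [KS] prove strong pure infiniteness of crossed products under residual outerness assumptions. Pasnicu–Phillips [PP] asked whether pure infiniteness passes to crossed products by arbitrary actions of finite groups.

### New results

An automorphism $\beta$ is **properly outer** if $\|\beta|_J-\operatorname{Ad}w\|=2$ for every nonzero invariant ideal $J$ and every unitary $w\in M(J)$. It is **residually properly outer** if it is properly outer on $A/I$ for every $\beta$-invariant ideal $I\neq A$. For simple $A$, this just means outer [KM, Theorem 2.13].

We call $\beta$ **nowhere centrally trivial** if $\{x-\beta(x):x\in F\}$ generates $F$ as an ideal.

**Theorem A.** *Let $A$ be a separable $\mathcal O_\infty$-stable C\*-algebra and $\alpha\in\operatorname{Aut}(A)$. The following are equivalent.*

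*(a) $\alpha$ has the Rokhlin property.*

*(b) $\alpha$ has finite Rokhlin dimension.*

*(c) $\alpha^k$ is nowhere centrally trivial for every $k\neq0$.*

*If $A$ is nuclear, they are also equivalent to each of the following.*

*(d) $\alpha^k$ is residually properly outer for every $k\ne0$.*

*(e) Every ideal of $A\rtimes_\alpha\mathbb Z$ has the form $I\rtimes_\alpha\mathbb Z$ for an invariant ideal $I$ of $A$.*

The theorems of [N1, N2] are contained in the simple unital case of (a)⇔(d).

**Theorem B.** *Let $\alpha$ be an action of a countable group $G$ on a separable $\mathcal O_\infty$-stable C\*-algebra $A$. Consider the conditions:*

*(i) $\alpha$ is isometrically shift-absorbing;*

*(ii) $\alpha_g$ is nowhere centrally trivial for every $g\ne e$;*

*(iii) $\alpha_g$ is residually properly outer for every $g\neq e$.*

*Then (i)⇔(ii)⇒(iii). If $A$ is nuclear, all three are equivalent.*

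*If $G$ is infinite, amenable and residually finite, then the Rokhlin dimension of $\alpha$ is at most one when (i) holds, and is infinite otherwise.*

The third theorem assumes no simplicity, nuclearity or outerness.

**Theorem C.** *Every amenable action of a countable group on a separable $\mathcal O_\infty$-stable C\*-algebra is equivariantly $\mathcal O_\infty$-stable. In particular, this holds for every action of a countable amenable group.*

Section 7 gives applications to [PS] and [PP]. It also shows that nuclearity in Theorems A and B cannot be weakened to exactness, and that amenability in Theorem C cannot be dropped.

We use the known Rokhlin theorems only for the shift action on $\mathcal O_\infty$.

## 2. Preliminaries

Multiplication gives an equivariant homomorphism $F\otimes_{\max}A\to A_\infty$, $x\otimes a\mapsto xa$. If $A$ is $\mathcal O_\infty$-stable, then $F$ contains $\mathcal O_\infty$ unitally [Kir].

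We use two standard principles.

**(R) Reindexing.** *If $D\subset F$ is separable, unital and $G$-invariant, there are unital equivariant homomorphisms $\iota_1,\iota_2,\ldots:D\to F$ with pairwise commuting ranges.*

Indeed, passing to a fixed subsequence is a unital equivariant endomorphism of $F$. A sufficiently fast subsequence moves $D$ into the commutant of any given separable set.

**(S) Diagonal argument.** *Consider countably many \*-polynomial equations, with coefficients in $F$, in countably many unknown contractions and their $G$-translates. If every finite subsystem is solvable in $F$ with arbitrarily small error, then the whole system is solvable in $F$.*

To see this, represent better and better solutions by sequences of contractions. Use the $m$-th solution on the coordinates $n_m\le n<n_{m+1}$, where $n_m$ grows sufficiently fast.

We also use the following published results.

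**(OP1)** An automorphism $\beta$ of a separable C\*-algebra $A$ is properly outer if and only if the irreducible representations $\sigma$ with $\sigma\circ\beta\not\simeq\sigma$ are dense in the spectrum $\widehat A$. See [OP, III, Theorem 6.6] or [KM, Theorem 2.13].

**(OP2)** For separable $A$, every nonzero ideal of $A\rtimes_\alpha\mathbb Z$ meets $A$ nontrivially if and only if all nonzero powers of $\alpha$ are properly outer [OP, KM].

**(Sz)** An action on a separable $A$ is equivariantly $\mathcal O_\infty$-stable if and only if the fixed point algebra $F^\alpha$ contains $\mathcal O_\infty$ unitally [Sz1, Theorem 3.7].

**Lemma 2.1.** *Let $K\subset G$ be finite with $e\in K$. Let $\lambda_{ij}(g)$, for $1\le i,j\le n$ and $g\in K$, be scalars with $\lambda_{ij}(e)=\delta_{ij}$. Suppose that for every finite $\Lambda\subset A_{sa}$ and every $\varepsilon>0$ there are $y_1,\dots,y_n\in A_\infty$ with $\|y_i\|\le1+\varepsilon$ and*
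$$\|y_i^*a\,\alpha_g(y_j)-\lambda_{ij}(g)a\|\le\varepsilon\qquad(a\in\Lambda,\ g\in K).$$
*Then there are isometries $v_i\in F$ with $v_i^*\alpha_g(v_j)=\lambda_{ij}(g)1$ for $g\in K$.*

*Proof.* Select one good coordinate from each of a sequence of better and better solutions. This gives contractions $y_i\in A_\infty$ with $y_i^*a\,\alpha_g(y_j)=\lambda_{ij}(g)a$ for all $a\in A$. Taking $g=e$, we obtain
$$|ay_i-y_ia|^2=a^*y_i^*y_ia-a^*a\le0.$$
So $y_i$ commutes with $A$. Its class $v_i\in F$ has the required properties. ∎

## 3. Isometries with orthogonal orbits

In Sections 3–6, $A$ is $\mathcal O_\infty$-stable. The next lemma is our substitute for invariant Cuntz isometries, and it holds for every action. The first step of its proof is a central sequence version of the separation idea in [KS].

**Lemma 3.1.** *For every action $\alpha:G\curvearrowright A$ there are isometries $t_1,t_2,\ldots\in F$ and contractions $\theta(g)\in F$ such that*
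$$t_a^*\alpha_g(t_b)=\delta_{ab}\,\theta(g)\qquad(a,b\ge1,\ g\in G).\tag{3.1}$$

*Proof.* Fix a finite set $K\ni e$ and a prime $p$. We first find isometries $r_1,\dots,r_p\in F$ with
$$r_i^*\alpha_g(r_j)=0\qquad(i\ne j,\ g\in K).$$

Take isometries $v,w\in F$ with $v^*w=0$. For a single triple $(i,j,g)$, the choice $r_i=v$, $r_j=\alpha_{g^{-1}}(w)$, and $r_l=1$ for the other $l$, works. By (R), we may put the solutions for different triples in commuting invariant subalgebras. Their coordinatewise product works for all triples.

By (R) again, take two such families $(r_i)$ and $(r_j')$ in commuting invariant subalgebras. Let $\omega=\exp(2\pi\sqrt{-1}/p)$, and put
$$t_a=\frac1p\sum_{i,j=1}^p\omega^{aij}r_ir'_j\qquad(1\le a\le p).$$
For $g\in K$, write $c_i=r_i^*\alpha_g(r_i)$ and $c_j'=r_j'^*\alpha_g(r_j')$. Then
$$t_a^*\alpha_g(t_b)=\frac1{p^2}\sum_{i,j}c_i\,\omega^{(b-a)ij}\,c_j'.$$

For $a=b$ this is independent of $a$, and it equals $1$ when $g=e$. For $a\neq b$, the matrix $(\omega^{(b-a)ij})_{i,j}$ is $\sqrt p$ times a unitary. The row $(c_i)$ and the column $(c'_j)$ have norm at most $\sqrt p$. Hence $\|t_a^*\alpha_g(t_b)\|\le p^{-1/2}$.

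Let $K$ and $p$ grow, and apply (S). ∎

**Proposition 3.2.** *An automorphism $\beta$ of $A$ is nowhere centrally trivial if and only if there is an isometry $s\in F$ with $s^*\beta(s)=0$.*

*Proof.* Given such an $s$, we have $s^*(s-\beta(s))=1$.

Conversely, suppose $\beta$ is nowhere centrally trivial. The identity
$$(x-\beta(x))y=(xy-\beta(xy))-\beta(x)(y-\beta(y))$$
shows that the algebraic left ideal generated by the elements $x-\beta(x)$ is two-sided. It therefore contains $1$. Since unitaries span $F$, there are unitaries $u_1,\dots,u_n\in F$ and $\delta>0$ with $\sum_i|u_i-\beta(u_i)|^2\ge\delta$.

Put
$$c=\frac1n\sum_i\frac{1+u_i^*\beta(u_i)}2.$$
Convexity of $x\mapsto|x|^2$ and the parallelogram law give
$$|c|^2\le1-\frac1{4n}\sum_i|u_i-\beta(u_i)|^2\le 1-\frac\delta{4n}.$$

Take $(t_a)$ from Lemma 3.1 for the $\mathbb Z$-action generated by $\beta$. By (R), assume that the $t_a$ and the $u_i$ lie in commuting invariant subalgebras. Then
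$$s_0=(2n)^{-1/2}\sum_{i=1}^n(t_i+t_{n+i}u_i)$$
is an isometry, and $s_0^*\beta(s_0)=\theta(1)c$ has norm at most $\|c\|<1$.

The product $s$ of $m$ commuting copies of $s_0$, given by (R), is an isometry with $\|s^*\beta(s)\|\le\|c\|^m$. Apply (S). ∎

**Proposition 3.3.** *If $s\in F$ is an isometry with $s^*\beta(s)=0$, then $\beta$ is residually properly outer.*

*Proof.* Let $B=J/I\neq0$, where $I\subset J$ are invariant ideals of $A$, and let $w\in M(B)$ be unitary.

Put $r=\beta(s)$ and $x=ss^*-rr^*$. Then $\|x\|\le1$, $r^*\beta(x)r=1$ and $r^*xr=-1$. Represent $x$ and $r$ by sequences of contractions $(x_n)$ and $(r_n)$ in $A$. They act on $B$ as multipliers and asymptotically commute with its elements.

Let $b\in B$ be a contraction. Since $bw^*$ and $wbw^*$ lie in $B$, we have $wx_nbw^*-x_nwbw^*\to0$. Consequently
$$r_n^*\big(\beta(x_nb)-wx_nbw^*\big)r_n\longrightarrow\beta(b)+wbw^*.$$
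Thus $\|\beta|_B-\operatorname{Ad}w\|\ge\|\beta(b)+wbw^*\|$. As $b$ runs through an approximate unit, the right side tends to $2$. ∎

## 4. From outerness to central sequences

We now prove the converse of Proposition 3.3 for nuclear algebras.

The first ingredient is a separation lemma. It is in the spirit of Kirchberg's Hahn–Banach theorem for cones of completely positive maps [KR]. Operations on tuples are coordinatewise.

**Lemma 4.1.** *Let $A$ be separable and nuclear. Let $\mathcal S\subset(A_{sa})^n$ be a convex cone with $c^*\mathcal Sc\subset\mathcal S$ for all $c\in A$, and let $v\in(A_{sa})^n$. Let $\Omega$ be the class of irreducible representations $\sigma$ such that $\sigma(v)$ lies in the weak operator closure of $\sigma(\mathcal S)$.*

*If every primitive ideal is an intersection of kernels of members of $\Omega$, then $v$ lies in the norm closure of $\mathcal S$.*

*Proof.* Suppose not. For a tuple $f=(f_j)$ of self-adjoint functionals, write $f(s)=\sum_jf_j(s_j)$. Let $X$ be the weak\* compact convex set of pairs $(\psi,f)$ with
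$$\psi\ge0,\qquad\|\psi\|\le1,\qquad-\psi\le f_j\le\psi,\qquad f|_{\mathcal S}\ge0.$$
By Hahn–Banach separation, Jordan decomposition and scaling, some point of $X$ has $f(v)<0$. Hence some extreme point $(\psi,f)$ has $f(v)<0$.

Let $(\pi,\xi)$ be the GNS representation of $\psi\ne0$. There are self-adjoint contractions $T_j\in\pi(A)'$ with $f_j(a)=\langle\xi,\pi(a)T_j\xi\rangle$. Since $f(c^*sc)\ge0$ for all $c\in A$,
$$\sum_j\pi(s_j)T_j\ge0\qquad(s\in\mathcal S).\tag{4.1}$$

Suppose $z$ is a nontrivial central projection of $\pi(A)''$. Replace $\xi$ by $z\xi$ and by $(1-z)\xi$, each rescaled to have norm $\|\xi\|$. By (4.1), this gives two distinct points of $X$, of which $(\psi,f)$ is a proper convex combination. This contradicts extremality, so $\pi$ is a factor representation. Its kernel $P$ is prime, and hence primitive because $A$ is separable.

Since $\pi(A)''$ is a factor, the multiplication map on the algebraic tensor product $\pi(A)\odot\pi(A)'$ is injective. Since $A/P$ is nuclear, this map extends to a faithful representation of $(A/P)\otimes_{\min}\pi(A)'$. Thus (4.1) says that $\sum_j(s_j+P)\otimes T_j\ge0$.

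For $\sigma\in\Omega$ with $\ker\sigma\supset P$, it follows that $\sum_j\sigma(s_j)\otimes T_j\ge0$ for all $s\in\mathcal S$. Positivity can be tested on finite sums of elementary tensors of vectors. It therefore passes to weak operator limits in the first variable, and
$$\sum_j\sigma(v_j)\otimes T_j\ge0.$$
These $\sigma$ are jointly faithful on $A/P$, so $\sum_j(v_j+P)\otimes T_j\ge0$. Hence $f(v)\ge0$, a contradiction. ∎

The second ingredient combines excision [AAP] with Kishimoto's use of inequivalent pure states [Kis].

**Lemma 4.2.** *Let $\sigma$ be an irreducible representation with $\sigma\circ\beta\not\simeq\sigma$, and let $V\subset H_\sigma$ be finite dimensional. There is a sequence $x_n\in A$ such that $\sigma(x_n)$ fixes $V$ pointwise and $\|x_n^*a\beta(x_n)\|\to0$ for every $a\in A$.*

*Proof.* Fix a unit vector $\xi$, and let $L=\{b\in A:\sigma(b)\xi=0\}$. Choose a dense sequence $(b_m)_{m\ge1}$ in the unit ball of $L$. In the unitization of $A$, put
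$$h=1-\sum_m2^{-m}b_m^*b_m.$$
Then $0\le h\le1$ and $\sigma(h)\xi=\xi$. Also $|b_mh^n|^2\le2^m(1-h)h^{2n}\to0$. Hence $bh^n\to0$ for every $b\in L$.

Let $a\in A$, and put $\sigma'=\sigma\circ\beta^{-1}$. Apply Kadison's transitivity theorem to the inequivalent representations $\sigma$ and $\sigma'$. It gives a self-adjoint $d\in A$ with
$$\sigma(d)\xi=0,\qquad\sigma'(d)\sigma'(a)\xi=\sigma'(a)\xi.$$
Then $da\in L^*$ and $a-da\in\beta(L)$. Therefore $h^na\beta(h^n)\to0$.

Let $(\xi_i)$ be an orthonormal basis of $V$. By transitivity, choose $c_i,d_i\in A$ with $\sigma(c_i)\xi_j=\delta_{ij}\xi$ and $\sigma(d_i)\xi=\xi_i$. Then $x_n=\sum_id_ih^nc_i$ has both required properties. ∎

**Proposition 4.3.** *Let $A$ be separable, nuclear and $\mathcal O_\infty$-stable. Suppose that $\beta$ is properly outer on $A/P$ for every $\beta$-invariant primitive ideal $P$. Then there is an isometry $s\in F$ with $s^*\beta(s)=0$.*

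*Proof.* Every primitive ideal $P$ is an intersection of kernels of irreducible representations $\sigma$ with $\sigma\circ\beta\not\simeq\sigma$. If $\beta(P)=P$, this is (OP1) for $A/P$. Otherwise, any irreducible representation with kernel $P$ will do.

Fix $a_1,\dots,a_n\in A_{sa}$ and $\varepsilon>0$, and put $a_0=1$. Choose a positive contraction $u\in A$ with $\|ua_ju-a_j\|\le\varepsilon$ for $1\le j\le n$. Let
$$Y=\{x\in A:\ \|x^*a_j\beta(x)\|\le1\text{ for }1\le j\le n\}.$$
Let $\mathcal S\subset(A_{sa})^{n+2}$ consist of the finite sums of tuples
$$(c^*x^*a_0xc,\ \dots,\ c^*x^*a_nxc,\ c^*c),\qquad x\in Y,\ c\in A.$$
This is a convex cone, invariant under conjugation by elements of $A$. Put
$$v=(ua_0u,\dots,ua_nu,0).$$

Let $\sigma$ be irreducible with $\sigma\circ\beta\not\simeq\sigma$. Let $V\subset H_\sigma$ be finite dimensional, and let $\delta>0$. By Lemma 4.2 there is $x\in A$ such that $\sigma(x)$ fixes $\sigma(u)V$ pointwise and $\delta^{-1}x\in Y$.

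Consider the tuple defined by the pair $(\delta^{-1}x,\delta u)$. Under $\sigma$, its first $n+1$ entries have the same compressions to $V$ as those of $v$. Its last entry has norm at most $\delta^2$. So $\sigma(v)$ lies in the weak operator closure of $\sigma(\mathcal S)$.

Lemma 4.1 now gives finitely many $x_i\in Y$ and $c_i\in A$ with
$$\Big\|\sum_ic_i^*x_i^*a_jx_ic_i-ua_ju\Big\|\le\varepsilon\quad(0\le j\le n),\qquad\Big\|\sum_ic_i^*c_i\Big\|\le\varepsilon.$$

Take $(t_i)$ from Lemma 3.1 for the $\mathbb Z$-action generated by $\beta$, and put $y=\sum_it_ix_ic_i\in A_\infty$. Then $y^*a_jy=\sum_ic_i^*x_i^*a_jx_ic_i$. Hence $\|y\|^2\le1+\varepsilon$, and $\|y^*a_jy-a_j\|\le2\varepsilon$ for $j\geq1$.

By (3.1), for $j\ge1$,
$$y^*a_j\beta(y)=\theta(1)\sum_ic_i^*\big(x_i^*a_j\beta(x_i)\big)\beta(c_i).$$
The middle factors are contractions, so this has norm at most $\|\sum_ic_i^*c_i\|\le\varepsilon$. Apply Lemma 2.1 with $K=\{0,1\}\subset\mathbb Z$. ∎

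## 5. Proofs of Theorems A and B

**The equivalences in Theorem B.** Propositions 3.2 and 3.3 give (i)⇒(ii)⇒(iii). For nuclear $A$, Propositions 4.3 and 3.2 give (iii)⇒(ii).

Assume (ii), and let $K\subset G\setminus\{e\}$ be finite. For $g\in K$, Proposition 3.2 gives an isometry $s_g\in F$ with $s_g^*\alpha_g(s_g)=0$. By (R), put these isometries in commuting $G$-invariant subalgebras. Their product $s$ satisfies $s^*\alpha_g(s)=0$ for all $g\in K$. Now (S) gives (i).

**The shift model.** For infinite $G$, write $\mathcal O_\infty=C^*(S_h:h\in G)$, and put $\gamma_g(S_h)=S_{gh}$. If $s$ witnesses (i), then $S_h\mapsto\alpha_h(s)$ defines a unital equivariant homomorphism
$$(\mathcal O_\infty,\gamma)\longrightarrow(F,\alpha).\tag{5.1}$$

Each $\gamma_g$ with $g\ne e$ is outer. Indeed, if $\gamma_g=\operatorname{Ad}w$, then $S_{gh}^*wS_h=w$ for every $h$. But any \*-polynomial $w'$ in the generators satisfies $S_{gh}^*w'S_h=0$ for all but finitely many $h$. This would force $\|w-w'\|\geq1$ for all such $w'$, which is impossible.

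**Rokhlin dimension.** Let $G$ be infinite, amenable and residually finite. By the theorem of [Sz2] quoted in the introduction, $\gamma$ has Rokhlin dimension at most one. If (i) holds, (5.1) carries approximate towers in $\mathcal O_\infty$ into $F$, and (S) makes them exact. So $\alpha$ has Rokhlin dimension at most one.

Conversely, suppose the Rokhlin dimension is finite, and let $g\ne e$. Take towers for a finite-index normal subgroup not containing $g$. Every tower element $f$ satisfies $f\alpha_g(f)=0$, so
$$f^2=f\,(f-\alpha_g(f)).\tag{5.2}$$
Thus all tower elements lie in the closed ideal generated by $\{x-\alpha_g(x):x\in F\}$. Their sum is $1$, so (ii) holds. This completes the proof of Theorem B. ∎

**Proof of Theorem A.** Theorem B gives (b)⇔(c). It also gives (c)⇔(d) when $A$ is nuclear.

For (a)⇒(c), apply (5.2) to towers with $M>|k|$.

For (c)⇒(a), use (5.1) with $G=\mathbb Z$. The shift on $\mathcal O_\infty$ has the Rokhlin property by Nakamura's theorem [N2, Theorem 1]. Its approximate towers map into $F$, and (S) makes them exact.

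It remains to treat (e). Apply (OP2) to the quotients $(A/I)\rtimes\mathbb Z=(A\rtimes\mathbb Z)/(I\rtimes\mathbb Z)$. This shows that (e) is equivalent to:

(e′) For every $\alpha$-invariant ideal $I\ne A$ and every $k\neq0$, $\alpha^k$ is properly outer on $A/I$.

Clearly (d)⇒(e′). Assume (e′), and let $P$ be a primitive ideal with $\alpha^k(P)=P$, where $k\neq0$. Let $P=P_0,\dots,P_{m-1}$ be its distinct translates under powers of $\alpha$. None contains another, because the orbit is finite. Put
$$I=\bigcap_{j}P_j,\qquad J=\bigcap_{j\ne0}P_j,$$
with $J=A$ if $m=1$.

Since $P$ is prime, $J\not\subset P$. So $J/I\cong(J+P)/P$ is a nonzero $\alpha^k$-invariant ideal of both $A/I$ and $A/P$. By (e′), $\alpha^k$ is properly outer on this ideal. Its spectrum is dense in that of the prime algebra $A/P$. By (OP1), $\alpha^k$ is properly outer on $A/P$.

For nuclear $A$, Propositions 4.3 and 3.2 now give (c). ∎

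## 6. Proof of Theorem C

Recall that $\alpha$ is **amenable** [AD] if there is a net of finitely supported functions $\zeta_i:G\to Z(A^{**})$ with $\sum_h|\zeta_i(h)|^2\le1$ and
$$\sum_h\zeta_i(h)^*\alpha_g(\zeta_i(g^{-1}h))\longrightarrow1\quad\text{ultraweakly, for each }g\in G.\tag{6.1}$$
By [OS], this agrees with the definition used in [GS, PS]. Every action of an amenable group is amenable.

Our aim is to improve (3.1) until $\theta=1$. We first make the coefficients commute by averaging over commuting copies, and then we use amenability. Averages over commuting copies and central amenability weights also appear, in a tracial setting, in [OA1, Ga].

Fix $(t_a)$ and $\theta$ as in Lemma 3.1. Let $D$ be the C\*-algebra generated by all translates of the $t_a$. Take $\iota_k:D\to F$ as in (R), and put $\theta_k=\iota_k\circ\theta$.

**Lemma 6.1.** *There are isometries $z_{k,a}\in F$, for $k,a\ge1$, with*
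$$z_{k,a}^*\alpha_g(z_{l,b})=\delta_{kl}\delta_{ab}\,\theta_k(g)\qquad(g\in G).$$

*Proof.* Fix $N$, and put $r=N2^N$. Let $R$ be the closed right ideal of $D$ generated by $\{\alpha_g(t_a):a\le r,\ g\in G\}$. By (3.1), the rule
$$T(\alpha_g(t_a)d)=\alpha_g(t_{a+r})d\qquad(a\le r,\ d\in D)$$
preserves the inner products $y^*y'$. It therefore extends to an equivariant linear isometry $T:R\to D$ with $T(y)^*T(y')=y^*y'$. Also $T(R)^*R=0$.

The hereditary subalgebra $R\cap R^*$ is invariant. By the usual convexity argument, it has an approximate unit $(q)$ of positive contractions with $\|\alpha_g(q)-q\|\to0$ for each $g$. This is a left approximate unit for $R$. Put
$$w_0=(1-q)^{1/2},\qquad w_1=T(q^{1/2}).$$
Then $w_0^*w_0+w_1^*w_1=1$. Along the approximate unit, for $g\in G$ and $a\le r$,
$$\sum_{i=0}^1w_i^*\alpha_g(w_i)\to1,\qquad w_i^*\alpha_g(t_a)\to0,\qquad t_a^*\alpha_g(w_i)\to0.\tag{6.2}$$

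For $k\le N$, choose an injection $\nu_k:\{1,\dots,N\}\times\{0,1\}^{k-1}\to\{1,\dots,r\}$. For $k,a\le N$, define
$$z_{k,a}=\sum_{\mathbf i\in\{0,1\}^{k-1}}\iota_1(w_{i_1})\cdots\iota_{k-1}(w_{i_{k-1}})\,\iota_k(t_{\nu_k(a,\mathbf i)}).$$
By (3.1),
$$z_{k,a}^*\alpha_g(z_{k,b})=\delta_{ab}\,\theta_k(g)\prod_{j<k}\iota_j\Big(\sum_{i=0}^1w_i^*\alpha_g(w_i)\Big).$$
So the $z_{k,a}$ are isometries, and this expression tends to $\delta_{ab}\theta_k(g)$.

Now let $k\ne l$. Every term of $z_{k,a}^*\alpha_g(z_{l,b})$ has, in the copy numbered $\min(k,l)$, a factor of the second or third type in (6.2). Hence $z_{k,a}^*\alpha_g(z_{l,b})\to0$. Apply (S). ∎

**Lemma 6.2.** *There are a commutative unital invariant C\*-subalgebra $C\subset F$, a function $\kappa:G\to C$, and isometries $s_{n,b}\in F$, for $n,b\ge1$, with*
$$s_{n,b}^*\alpha_g(s_{n',b'})=\delta_{nn'}\delta_{bb'}\,\kappa(g)^n\qquad(g\in G).$$

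*Proof.* Fix $N$. Assign distinct positive integers $\mu(n,b,\mathbf k)$ to all triples with $n,b\ge1$ and $\mathbf k\in\{1,\dots,N\}^n$. Put
$$s_{n,b}=N^{-n/2}\sum_{\mathbf k}z_{k_1,\mu(n,b,\mathbf k)}\,\iota_{k_2}(t_1)\cdots\iota_{k_n}(t_1).$$
By Lemma 6.1, these are isometries, and $s_{n,b}^*\alpha_g(s_{n',b'})=0$ unless $(n,b)=(n',b')$. Moreover,
$$\kappa_N(g):=s_{1,1}^*\alpha_g(s_{1,1})=\frac1N\sum_{k=1}^N\theta_k(g).$$

The element $s_{n,b}^*\alpha_g(s_{n,b})$ is an average over $\mathbf k$ of contractions. When the entries of $\mathbf k$ are distinct, the corresponding term is $\theta_{k_1}(g)\cdots\theta_{k_n}(g)$. The proportion of other tuples is at most $n^2/(2N)$. Therefore
$$\|s_{n,b}^*\alpha_g(s_{n,b})-\kappa_N(g)^n\|\le n^2/N.$$

For contractions $d,d'\in D$, the averages $N^{-1}\sum_k\iota_k(d)$ and $N^{-1}\sum_k\iota_k(d')$ commute up to $2/N$. This applies to all translates of the $\kappa_N(g)$ and their adjoints.

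All these relations are polynomial in the $s_{n,b}$ and their translates. Let $N\to\infty$ and apply (S). Take $C$ to be generated by the translates of the elements $\kappa(g)=s_{1,1}^*\alpha_g(s_{1,1})$. ∎

**Proof of Theorem C.** Put
$$\kappa(h,h')=\alpha_h(s_{1,1})^*\alpha_{h'}(s_{1,1})\in C,\qquad E_L(h,h')=\frac1L\sum_{n=1}^L\kappa(h,h')^n.$$
Choose an injection $\nu:\mathbb N^2\to\mathbb N$, and let $r_{L,b}=L^{-1/2}\sum_{n=1}^Ls_{n,\nu(L,b)}$. Then
$$\alpha_h(r_{L,b})^*\alpha_{h'}(r_{L',b'})=\delta_{LL'}\delta_{bb'}\,E_L(h,h').\tag{6.3}$$

Fix a finite set $K\subset G$ containing $e$, a finite set $\Lambda\subset A_{sa}$, and $\varepsilon>0$. Choose a positive contraction $u\in A$ with
$$\|ua\alpha_g(u)-a\|\le\varepsilon\qquad(a\in\Lambda,\ g\in K).$$

Let $B=C\otimes A$, with the diagonal action. Put $M=B^{**}$ and $\Gamma=(\Lambda\cup\{1\})\times K$. For a kernel $k:G\times G\to Z(M)$ and a finitely supported function $w:G\to M$, define $\Phi_{k,w}\in M^\Gamma$ by
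$$\Phi_{k,w}(a,g)=\sum_{h,h'}w_h^*\,a\,k(h,h')\,\alpha_g(w_{g^{-1}h'}).$$
Let $\mathcal P\subset B^\Gamma$ be the convex cone of finite sums of the $\Phi_{E_L,w}$, with $L\ge1$ and $w$ taking values in $B$.

*Claim. The function $\Psi(a,g)=ua\alpha_g(u)$ lies in the norm closure of $\mathcal P$.*

By the Hahn–Banach theorem, it suffices to show that $\Psi$ lies in the ultraweak closure $\mathcal Q$ of $\mathcal P$ in $M^\Gamma$. By Kaplansky's density theorem, $\mathcal Q$ contains $\Phi_{E_L,w}$ for all finitely supported $w:G\to M$.

On the closed unit disc, $L^{-1}\sum_{n=1}^Lz^n$ converges boundedly and pointwise to the indicator function of $\{1\}$. So $E_L(h,h')$ converges ultraweakly to the spectral projection $E(h,h')\in Z(M)$ of $\kappa(h,h')$ at $1$. Hence $\Phi_{E,w}\in\mathcal Q$ for all finitely supported $w:G\to M$.

At each character of $C$, the kernel $\kappa$ is the Gram matrix of a family of unit vectors. An entry equals $1$ exactly when the two vectors coincide. Borel functional calculus therefore gives
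$$E(h,h)=1,\qquad E(h,h')=E(h',h),\qquad E(h,h')E(h',h'')\le E(h,h'').\tag{6.4}$$
Also $\alpha_g(E(h,h'))=E(gh,gh')$.

The inclusion $A\to B$ induces a normal unital equivariant homomorphism $Z(A^{**})\to Z(M)$. We may thus regard the functions in (6.1) as taking values in $Z(M)$. For one such function $\zeta$, put
$$m_h=|\zeta(h)|^2,\qquad w_h=\varphi\Big(m_h,\ \sum_{h'}E(h,h')m_{h'}\Big)\in Z(M).$$
Here $\varphi(x,y)=x/\sqrt y$ and $\varphi(0,0)=0$. This function is continuous on $\{0\le x\le y\}$.

Fix $g\in K$. By equivariance of $E$, the elements $w'_h=\alpha_g(w_{g^{-1}h})$ are given by the same formula, with $m'_h=\alpha_g(m_{g^{-1}h})$ in place of $m_h$. Put
$$\rho(g)=\sum_{h,h'}w_hE(h,h')w'_{h'}.$$

Evaluate at a character of $Z(M)$. By (6.4), $E$ becomes the indicator of an equivalence relation on $G$. The weights $m$ and $m'$ become finitely supported measures of mass at most one. For each equivalence class $Q$ we have $\sum_{h\in Q}w_h=m(Q)^{1/2}$, and similarly for $w'$. So $\rho(g)$ takes the value
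$$\sum_Qm(Q)^{1/2}m'(Q)^{1/2}.$$
By the Cauchy–Schwarz inequality, this number lies between $\sum_h(m_hm'_h)^{1/2}$ and $1$. Since the character was arbitrary,
$$\operatorname{Re}\sum_h\zeta(h)^*\alpha_g(\zeta(g^{-1}h))\ \le\ \rho(g)\ \le\ 1.$$

By (6.1), $\rho(g)\to1$ ultraweakly along the net. For the function $wu:h\mapsto w_hu$, we have
$$\Phi_{E,wu}(a,g)=\rho(g)\,ua\alpha_g(u).$$
Hence $\Psi\in\mathcal Q$, which proves the claim.

Choose $\Phi=\sum_l\Phi_{E_{L_l},w^l}\in\mathcal P$ within $\varepsilon$ of $\Psi$ in each coordinate. Map $B$ canonically into $F\otimes_{\max}A$. For $i=1,2$, let $y_i\in A_\infty$ be the image of
$$\sum_l\sum_h\alpha_h(r_{L_l,\,2l+i})\,w^l_h\ \in\ F\otimes_{\max}A.$$
By (6.3), for $(a,g)\in\Gamma$, the element $y_i^*a\,\alpha_g(y_j)$ is the image of $\delta_{ij}\Phi(a,g)$. Taking $(a,g)=(1,e)$ gives $\|y_i\|^2\le1+\varepsilon$. We also get
$$\|y_i^*a\,\alpha_g(y_j)-\delta_{ij}a\|\le2\varepsilon\qquad(a\in\Lambda,\ g\in K).$$

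Lemma 2.1 and (S) yield $v_1,v_2\in F$ with $v_i^*\alpha_g(v_j)=\delta_{ij}1$ for all $g\in G$. Then $|v_i-\alpha_g(v_i)|^2=0$, so both are invariant. The isometries $v_2^nv_1$, $n\ge0$, have orthogonal ranges and generate a unital copy of $\mathcal O_\infty$ in $F^\alpha$. Apply (Sz). ∎

## 7. Applications and sharpness

**Corollary 7.1.** *If $A$ is separable and $\mathcal O_\infty$-stable and $\alpha:G\curvearrowright A$ is amenable, then $A\rtimes_\alpha G$ is $\mathcal O_\infty$-stable, and hence purely infinite.*

*Proof.* Cocycle conjugate actions have isomorphic crossed products. So Theorem C gives $A\rtimes_\alpha G\cong(A\rtimes_\alpha G)\otimes\mathcal O_\infty$. ∎

This answers the question of Pasnicu–Phillips [PP] for separable $\mathcal O_\infty$-stable algebras, with all countable amenable groups in place of finite ones. The preprint [OA2] states that every separable nuclear purely infinite C\*-algebra is $\mathcal O_\infty$-stable. Granting that result, which is not used in our proofs, Theorems A–C and Corollary 7.1 cover all such algebras.

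**Corollary 7.2.** *Let $\alpha$ and $\beta$ be amenable, equivariantly $\mathcal O_2$-stable actions of $G$ on separable stable nuclear C\*-algebras. Suppose that $\alpha_g$ and $\beta_g$ are residually properly outer for all $g\ne e$. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if the induced actions on the primitive ideal spaces are conjugate.*

*Proof.* The algebras are $\mathcal O_2$-stable, hence $\mathcal O_\infty$-stable. By Theorem B, both actions are isometrically shift-absorbing. With that hypothesis in place of residual proper outerness, the statement is the main theorem of [PS]. ∎

**Example 7.3 (exactness does not suffice).** Let $A=C^*_r(\mathbb F_2)\otimes\mathcal O_\infty$, which is simple and exact. Let $a,b$ be the free generators, and let $z\in\mathbb T$ have infinite order. Define $\alpha$ by $\lambda_a\mapsto z\lambda_a$ and $\lambda_b\mapsto\lambda_b$ on the first factor, and by the identity on the second.

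Suppose $\alpha^k=\operatorname{Ad}w$. A nonzero slice $y\in C_r^*(\mathbb F_2)$ of $w$ satisfies $z^k\lambda_ay=y\lambda_a$ and $\lambda_by=y\lambda_b$. The moduli of its Fourier coefficients are then conjugation invariant and square summable. So $y$ is a scalar, and $k=0$. Thus (d) holds.

Let $\xi\in\ell^2(\mathbb F_2)\otimes H_\psi$ be the GNS vector of $\tau\otimes\psi$, where $\tau$ is the trace and $\psi$ is any state on $\mathcal O_\infty$. By Murray and von Neumann, the conjugation representation on $\ell^2(\mathbb F_2\setminus\{e\})$ has spectral gap. Hence, for every bounded central sequence $(x_n)$ in $A$, the distance from $x_n\xi$ to $\delta_e\otimes H_\psi$ tends to zero.

The unitary $x\xi\mapsto\alpha(x)\xi$ fixes this subspace pointwise, so $\|(x_n-\alpha(x_n))\xi\|\to0$. But an isometry $s\in F$ with $s^*\alpha(s)=0$ would satisfy $|s-\alpha(s)|^2=2$. So no such isometry exists, and $\alpha$ does not have the Rokhlin property.

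**Example 7.4 (amenability is needed).** Let $G$ be nonamenable. Represent the shift model $(\mathcal O_\infty,\gamma)$ covariantly on the full Fock space over $\ell^2(G)$, with vacuum $\xi$.

The representation of $G$ on $\xi^\perp$ is a multiple of the regular representation. Hence almost invariant unit vectors are close to $\mathbb C\xi$. Two invariant isometries with orthogonal ranges in $F(\mathcal O_\infty)$ would, when their representing sequences are applied to $\xi$, give almost invariant and almost orthonormal pairs of vectors. This is impossible. By (Sz), $\gamma$ is not equivariantly $\mathcal O_\infty$-stable.
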